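\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\abs}[1]{\left\vert #1 \right\vert}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbb{H}^4}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{plaintheorem}{Theorem}

\title{NON-UNIQUENESS AND LARGE SELF-SIMILAR SOLUTIONS FOR THE
MAXWELL-KLEIN-GORDON EQUATIONS IN $1+4$ DIMENSIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that solutions of the Maxwell-Klein-Gordon system on $\R^{1+4}$
are not unique, even modulo gauge, for a dense set of data in $H^s$, for
every $s<1$. The competing solutions are all limits of smooth ones. We
also construct global self-similar solutions for homogeneous data of any
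size whose potential and electric field are tangent to spheres, and show
that these need not be unique either.
\end{abstract}

\section{Introduction}
The aim of this paper is to show that the Maxwell-Klein-Gordon (MKG)
equations on $\R^{1+4}$ cease to determine the evolution as soon as the
Sobolev regularity of the data drops below the energy norm $H^1$. Our
basic example has no electromagnetic field at time zero, and a scalar
field which is real and smooth except at one point. One solution is a free
wave, for which the electromagnetic field vanishes forever. We find a
continuum of others, in which an electromagnetic field appears
spontaneously.

Local well-posedness in $H^s$, $s>1$, was proved by Selberg \cite{Se}. The
critical case $s=1$, left open there, was settled by
Krieger-Sterbenz-Tataru \cite{KST} for small energy, following the work of
Rodnianski-Tao \cite{RT} in high dimensions, and by Oh-Tataru \cite{OT}
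and Krieger-L\"uhrmann \cite{KL} for large energy. These papers treat the
massless system; for positive mass and small energy see Gavrus \cite{Ga}.
For $s<1$, ill-posedness is predicted in \cite[Section 1.3]{Se}, where it
is shown that iteration must fail. As pointed out there, the usual proof
by rescaling a blow-up solution is not available in this dimension. On the
other hand, Krieger-L\"uhrmann-Staffilani \cite{KLS} have solved the
equations below $H^1$ for small random data.

The closest earlier non-uniqueness results that we know of concern
equivariant wave maps and Yang-Mills fields in supercritical dimensions,
and are due to Shatah and Tahvildar-Zadeh \cite{ST} and Cazenave, Shatah
and Tahvildar-Zadeh \cite{CST}. They exploit the fact that a self-similar
solution satisfies an elliptic equation inside the light cone, and we do
the same in Theorem \ref{SelfSimilar}. The plan of constructing large
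self-similar solutions, and deriving non-uniqueness from their
instability, is that of Jia and \v Sver\'ak \cite{JS1,JS2} for the
Navier-Stokes equations. It was carried out with an external force by
Albritton, Bru\'e and Colombo \cite{ABC}. For MKG no force is needed, and
the instability can be checked by hand. Ill-posedness in the weaker sense
of norm inflation or loss of regularity is well known for supercritical
wave equations \cite{CCT,Le}.

We do not settle the other expectation recorded in \cite{Se}, that smooth
solutions can break down in every dimension $n\ge5$. For recent progress
on the scalar analogue of that problem, see \cite{CIP,SWZ}.

\subsection{The Maxwell-Klein-Gordon system}
We use the metric $\operatorname{diag}(-1,1,1,1,1)$, and write $r=\abs x$,
$D_\mu=\partial_\mu+iA_\mu$ and $F=dA$. For a mass $m\ge0$, the system is
\begin{equation}\label{MKG}
 \partial^\nu F_{\mu\nu}=\Im\bigl(\phi\overline{D_\mu\phi}\bigr),
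 \qquad D_\mu D^\mu\phi=m^2\phi .
\end{equation}
The gauge transformations $(A,\phi)\to(A+d\chi,e^{-i\chi}\phi)$ preserve
\eqref{MKG}, the field $F$, and the energy
$$
 E=\frac12\int_{\R^4}\Bigl(\sum_{\mu<\nu}F_{\mu\nu}^2
 +\sum_\mu\abs{D_\mu\phi}^2+m^2\abs\phi^2\Bigr)dx .
$$
In the Coulomb gauge $\partial^jA_j=0$, by \emph{$H^s$ data} we mean
initial values of $(A_j,\phi)$ in $H^s$ and of their time derivatives in
$H^{s-1}$, the two vector fields being divergence free. The component
$A_0$ is then given by an elliptic equation; see \cite{Se}.

Note that $(0,\Phi)$ solves \eqref{MKG} whenever $\Phi$ is real and
$\square\Phi=m^2\Phi$.

\subsection{Main results}
Let $\zeta\in C_c^\infty(\R^4)$ be real and equal to $1$ near the origin.
We consider the data
\begin{equation}\label{Data}
 A_j=\partial_tA_j=0,\qquad
 \phi=\lambda\,\zeta(x)\,\frac{x^1}{r^2}\,\frac{\sinh mr}{mr},
 \qquad \partial_t\phi=0,
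\end{equation}
where the last quotient is $1$ if $m=0$. The Fourier transform of this
function is $O(\abs\xi^{-3})$. It therefore lies in the critical Besov
space $B^1_{2,\infty}$, and in $H^s$ for all $s<1$.

\begin{theorem}\label{Main}
Let $m\ge0$ and let $k\ge3$ be an integer. If $\lambda$ is large enough,
there are $T>0$ and solutions $U^\varepsilon=(A^\varepsilon,\phi^\varepsilon)$,
$-1\le\varepsilon\le1$, of \eqref{MKG},\eqref{Data} in the Coulomb gauge,
such that:
\begin{itemize}
\item[(a)] $A_0^\varepsilon\in C([0,T],\dot H^1)$, and for every $s<1$,
\begin{equation}\label{Reg}
 A_j^\varepsilon,\phi^\varepsilon\in C([0,T],H^s)\cap C^1([0,T],H^{s-1}).
\end{equation}
\item[(b)] $F^\varepsilon$ belongs to $C^k([0,T]\times\R^4)$ and is
supported in $r\le t$. Moreover, $F^0=0$.
\item[(c)] If $\varepsilon\ne\varepsilon'$, then
$F^\varepsilon\ne F^{\varepsilon'}$ on every slab $(0,T')\times\R^4$.
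\end{itemize}
Furthermore, for each $s<1$, the $H^s$ data which have a continuum of gauge
inequivalent local solutions in the class \eqref{Reg} are dense.
\end{theorem}

Approximation by smooth solutions does not single out any one of the
$U^\varepsilon$.

\begin{theorem}\label{Approx}
In Theorem \ref{Main}, after decreasing $T$, there are smooth Coulomb
solutions $U^{\varepsilon,N}$ on $[0,T]$, defined for all large $N$ and with
data in every Sobolev space, such that:
\begin{itemize}
\item[(a)] As $N\to\infty$, $U^{\varepsilon,N}\to U^\varepsilon$ in the
space \eqref{Reg} for every $s<1$, and $F^{\varepsilon,N}\to F^\varepsilon$
uniformly.
\item[(b)] The energy of $U^{\varepsilon,N}$ is at most $CN$.
\item[(c)] The data of $U^{\varepsilon,N}$ and $U^{0,N}$ differ by at most
$Ce^{-N}$ in $H^k\times H^{k-1}$.
\end{itemize}
\end{theorem}

In particular, the map from smooth data to $F$ has no continuous extension
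to $H^s$, $s<1$, even with values in distributions. The theorem also
limits the finite energy theory. Suppose that for smooth solutions of
energy at most $E$ one can bound some norm of $F-F'$ on the slab by $K(E)$
times a fixed positive power of the $H^k$ distance between the data. Then
$K(E)\ge e^{cE}$ for large $E$.

Our last result concerns $m=0$, when \eqref{MKG} is scale invariant. A
solution is \emph{self-similar} if $A_\mu$ and $\phi$ are homogeneous of
degree $-1$ in $(t,x)$.

\begin{theorem}\label{SelfSimilar}
Let $m=0$. Prescribe at $t=0$ smooth functions on $\R^4\setminus\{0\}$ of
any size, with $A_j,\phi$ homogeneous of degree $-1$ and $F_{0j},D_0\phi$
homogeneous of degree $-2$. Assume the Gauss law
$\partial^jF_{0j}=\Im(\phi\overline{D_0\phi})$, and that
$x^jA_j=x^jF_{0j}=0$. Then:
\begin{itemize}
\item[(a)] There is a self-similar solution on $[0,\infty)\times\R^4$ with
these data. It is smooth off the cone $r=t$, and locally H\"older
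continuous of order $1/2$ for $t>0$.
\item[(b)] If $\phi=\lambda x^1/r^2$ with $\lambda$ large, and the other
data vanish, there are at least three such solutions with different
fields $F$.
\end{itemize}
\end{theorem}

\subsection{Scaling and the source of the instability}
Where a real wave changes sign across a timelike hypersurface, it looks
like $\kappa x^1$ in a suitable frame. It can lower its energy there by
moving off the real axis and creating a gauge field. The linearized
problem reduces to the harmonic oscillator
$$
 -\partial_1^2+\kappa^2(x^1)^2-2\kappa ,
$$
whose lowest eigenvalue is $-\kappa$. The same operator is responsible for
the Nielsen-Olesen instability of constant Yang-Mills fields \cite{NO}.

A smooth wave amplifies perturbations only by a bounded factor in finite
time. The wave with data \eqref{Data} presents the same nodal surface at
every small scale, and perturbations grow like $t^\mu$ with
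$\mu\gtrsim\sqrt\lambda$. They can therefore start from zero at $t=0$.

\subsection{Function spaces}
Let $\W$ be the class of pairs $(A,\phi)$ which, together with their first
derivatives, are continuous in $t\ge0$ with values in
$L^p_{\rm loc}(\R^4)$, for every $1\le p<2$. By Sobolev embedding such
fields are in $L^q_{\rm loc}$ for all $q<4$, so the nonlinear terms in
\eqref{MKG} are locally integrable. By a \emph{solution} we always mean a
member of $\W$ which satisfies \eqref{MKG} as a distribution for $t>0$.

We write $\Hyp$ for the unit future hyperboloid, and $\rho$ for the
distance in $\Hyp$ from $(1,0)$. On a Riemannian manifold, $\Delta\le0$ is
the scalar Laplacian, $\delta$ is the adjoint of $d$, and
$\Delta_1=d\delta+\delta d\ge0$ acts on one-forms. Recall that
$-\Delta\ge9/4$ on $\Hyp$. Since $\Hyp$ has bounded geometry, the Sobolev
embeddings and elliptic estimates in $H^K(\Hyp)$ take their usual form. For
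a field $X$ on $\R_\sigma\times\Hyp$ we put $X'=\partial_\sigma X$ and
$$
 \norm{X(\sigma)}_K=\norm{X(\sigma)}_{H^K}+\norm{X'(\sigma)}_{H^{K-1}} .
$$

\noindent\emph{Note:} Unless we say otherwise, constants may depend on
$m,k,\lambda$ and $\zeta$. They never depend on $N$ or $\varepsilon$.

\subsection{Reformulation inside the light cone}
Put $\tau=(t^2-r^2)_+^{1/2}$. In the cone $r<t$ we use the coordinates
$\sigma=\log\tau$ and $\omega=(t,x)/\tau\in\Hyp$. The metric becomes
$e^{2\sigma}(-d\sigma^2+g_{\Hyp})$, and
$$
 t-r=e^{\sigma-\rho}.
$$
Define
$$
 R=-\frac{\lambda\,\omega^1}{(1+\omega^0)^2},\qquad
 \gamma(\sigma)=\frac{\sin m\tau}{m\tau}.
$$
Then $\gamma-1$ and its derivatives are $O(e^{2\sigma})$ for $\sigma\le0$.
Also $\abs{\nabla^jR}\le C_j\lambda e^{-\rho}$ with absolute constants
$C_j$, because $\omega^0=\cosh\rho$ and all covariant derivatives of the
$\omega^\nu$ are $O(e^\rho)$.

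\begin{lemma}\label{Free}
The solution $\Phi$ of $\square\Phi=m^2\Phi$ with the data \eqref{Data}
satisfies $(0,\Phi)\in\W$. For $t>0$ it is smooth off the cone $r=t$, and
near the cone it has the form $\Phi_1+\tau\Phi_2$ with $\Phi_1,\Phi_2$
smooth. If $T$ is small, then for $r<t\le T$,
$$
 \Phi=e^{-\sigma}\gamma R,\qquad
 \abs\Phi+\abs{\partial\Phi}\lesssim(t-r)^{-2}.
$$
The function $e^{-\sigma}\gamma R$ solves the same equation in the whole
region $r<t$.
\end{lemma}

The proof is in the Appendix.

Now write $\phi=e^{-\sigma}\psi$ and $A=\alpha\,d\sigma+a$, where $a$ is a
one-form on $\Hyp$. Let $e=a'-d\alpha$, which is the contraction of $F$
with $\partial_\sigma$. Let $J_\sigma\,d\sigma+J=\Im(\psi\overline{D\psi})$.
With roman indices referring to $\Hyp$, the system \eqref{MKG} reads
\begin{subequations}\label{Hyp}
\begin{gather}
 \dv e=J_\sigma,\qquad e'+e+\delta da=J,\label{HypA}\\
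 D_\sigma^2\psi+D_\sigma\psi-D^jD_j\psi-2\psi+m^2e^{2\sigma}\psi=0.
 \label{HypB}
\end{gather}
\end{subequations}
Set $\psi=\gamma R+v+iw$ with $v,w$ real. We use a background gauge of
't~Hooft type, namely $G=0$, where
$$
 G=\alpha'+\alpha-\dv a-Rw .
$$
This leads to the reduced system
\begin{subequations}\label{Red}
\begin{align}
 \alpha''+\alpha'-\Delta\alpha&=J_\sigma+Rw',\label{RedA}\\
 a''+a'+\Delta_1a&=J+d(Rw),\label{RedB}\\
 \psi''+\psi'-\Delta\psi-2\psi&=2i(a\cdot\nabla\psi-\alpha\psi')-iRw\psi
 \label{RedC}\\
 &\quad+(\alpha^2-\abs a^2-m^2e^{2\sigma})\psi .\notag
\end{align}
\end{subequations}

\begin{proposition}\label{Gauge}
A smooth solution of \eqref{Red} which satisfies $G=0$ and
$\dv e=J_\sigma$ at one value of $\sigma$ is a solution of \eqref{Hyp}.
\end{proposition}

\begin{proof}
Equations \eqref{RedA} and \eqref{RedB} say that
$$
 \dv e-J_\sigma=-G',\qquad e'+e+\delta da-J=-dG .
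$$
Equation \eqref{RedC} says that the left side of \eqref{HypB} equals
$iG\psi$, whence
$$
 (\partial_\sigma+1)J_\sigma-\dv J=-\abs\psi^2G .
$$
Apply $\partial_\sigma+1$ to the first identity and subtract the divergence
of the second. This gives $G''+G'-\Delta G+\abs\psi^2G=0$. Since $G$ and
$G'$ vanish initially, $G=0$.
\end{proof}

Let $X=(\alpha,a,v,w)$. When $\gamma=1$, the linear parts of $J_\sigma$ and
$J$ are $-Rw'-R^2\alpha$ and $w\,dR-R\,dw-R^2a$. Thus \eqref{Red} has the
form
\begin{equation}\label{X}
 X''+X'+\LL X=\mathcal N(X),\qquad
 \LL X=\begin{pmatrix}
 (-\Delta+R^2)\alpha\\
 (\Delta_1+R^2)a-2w\,dR\\
 (-\Delta-2)v\\
 (-\Delta-2+R^2)w-2a\cdot\nabla R
 \end{pmatrix}.
\end{equation}
Here $\mathcal N$ is a cubic polynomial in $X,\nabla X,X'$, of degree at
most one in the derivatives. Its coefficients are polynomials in
$R,dR,\gamma,\gamma'$ and $m^2e^{2\sigma}$. It has no constant term, by
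Lemma \ref{Free}, and the coefficients of its linear terms are
$O(e^{2\sigma})$ with all their derivatives.

From \eqref{X} we shall obtain the following result, in which $A$ is
measured by its Cartesian components.

\begin{theorem}\label{Cone}
Let $l\ge3$ be an integer, and let $\lambda$ be large, depending on $l$ and
$m$. There are $T\in(0,1)$ and $\rho_0>0$ such that for
$\abs\varepsilon\le1$ and large $N$, \eqref{MKG} has a smooth solution
$(A^N,e^{-\sigma}\gamma R+u^N)$ in $e^{-N}\le\tau\le T$ with these
properties:
\begin{itemize}
\item[(a)] {\bfseries(Support)} $(A^N,u^N)$ vanishes for
$t-r\le e^{-N-\rho_0}$. If $\varepsilon=0$, it vanishes identically.
\item[(b)] {\bfseries(Distinct limits)} As $N\to\infty$, $(A^N,u^N)$
converges in $C^l_{\rm loc}$ on $0<\tau\le T$ to a limit $(A,u)$. Different
values of $\varepsilon$ give fields $dA$ which differ in every neighborhood
of the origin.
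\item[(c)] {\bfseries(Vanishing at the cone)}
$\abs{\partial^\beta(A^N,u^N)}\lesssim(t-r)^{3l}$ for $\abs\beta\le l$.
\end{itemize}
\end{theorem}

This is proved in the next two sections. Let us first deduce Theorems
\ref{Main} and \ref{Approx} from it. We take $l=k+3$, and decrease $T$ so
that Lemma \ref{Free} applies.

\begin{proof}[Proof of Theorem \ref{Main}]
Since $\tau\le t$, the limit $(A,u)$ is defined for $r<t\le T$. By (c), its
extension by zero belongs to $C^l([0,T]\times\R^4)$, and vanishes to order
$l$ at $t=0$.

We claim that $(A,\Phi+u)$ solves \eqref{MKG} on the whole slab. Subtract
the equations satisfied by $(0,\Phi)$. Each remaining term contains $A$,
$u$ or one of their derivatives, and at most two factors $\Phi$ or
$\partial\Phi$. By (c) and Lemma \ref{Free} these terms are continuous
functions. Their sum vanishes off $r=t$, and hence everywhere.

To reach the Coulomb gauge, take $\chi=-\Delta^{-1}\partial^jA_j$ on each
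time slice. This is a convolution of $A$, which is supported in the unit
ball, with a kernel of size $\abs x^{-3}$. Therefore
\begin{equation}\label{chi}
 \norm\chi_{C^l}\lesssim\norm A_{C^l},
\end{equation}
and the same holds for space-time derivatives restricted to any one slice.
Let
$$
 U^\varepsilon=\bigl(A+d\chi,\ e^{-i\chi}(\Phi+u)\bigr).
$$
Its data are \eqref{Data}. The map $A\to\nabla\chi$ is bounded on Sobolev
spaces, $\Phi$ has the regularity \eqref{Reg}, and functions bounded in
$C^1$ are multipliers on $H^s$ for $\abs s\le1$. This proves (a). Parts (b)
and (c) are gauge invariant, and follow from Theorem \ref{Cone}.

For density it is enough to approximate $C_c^\infty$ data, with $0<s<1$.
Choose $x_0$ outside their support. The initial $A_0$ is harmonic near
$x_0$, so there $\partial_jA_0=\partial^i\Omega_{ij}$, with $\Omega$ smooth,
antisymmetric and zero at $x_0$. Let $\zeta_h$ be a cutoff to a ball of
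radius $h$ about $x_0$, and add $\partial^i(\zeta_h\Omega_{ij})$ to
$\partial_tA_j$. This field is divergence free and tends to zero in $L^2$ as
$h\to0$, and adding it does not change $A_0$.

The energy density of the new data vanishes near $x_0$. By the local energy
inequality, their smooth solution (see \cite{Se}) has $F=0$ and $\phi=0$
near $(0,x_0)$. After a smooth, compactly supported gauge transformation,
also $A=0$ there. Now add the translate to $x_0$ of $(A,\Phi+u)$, choosing
$\zeta$ with very small support. For a short time the two summands have
disjoint supports, so the sum is a solution. Undo the smooth gauge
transformation, and apply the translate of $\chi$. We obtain Coulomb
solutions whose data do not depend on $\varepsilon$. These data differ from
the smooth ones by $O(\norm{\Phi(0)}_{H^s})$, which tends to zero as the
cutoff $\zeta$ is rescaled to a point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Approx}]
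Let $\eta=e^{-N-\rho_0}$ and $t_N=e^{-N+\rho_0}$. By Lemma \ref{Free}, the
singular parts of $\Phi(T)$ and $\partial_t\Phi(T)$ are smooth multiples of
$(T-r)_+^{1/2}$ and $(T-r)_+^{-1/2}$. Multiply them by a smooth function of
$(T-r)/\eta$ which is $0$ below $1/2$ and $1$ above $1$. Let $\Phi^N$ be the
free Klein-Gordon wave with the resulting data at time $T$. It is smooth,
and equals $\Phi$ in the domain of dependence $t-r\ge\eta$, $t\le T$.
Inspection of the data gives, uniformly on $[0,T]$,
\begin{equation}\label{PhiN}
 E(0,\Phi^N)\lesssim N,\qquad
 \norm{(\Phi^N,\partial_t\Phi^N)}_{H^k\times H^{k-1}}\lesssim e^{kN}.
\end{equation}
The modified data converge in $W^{1,p}\times L^p$ for all $p<2$. Hence
$\Phi^N\to\Phi$ in \eqref{Reg} for all $s<1$.

If $t\ge t_N$ and $\tau\le e^{-N}$, then $t-r<\eta$. So $(A^N,u^N)$ extends
by zero to a smooth field on $[t_N,T]\times\R^4$, supported where
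$\Phi^N=\Phi$. Thus $(A^N,\Phi^N+u^N)$ is a smooth solution. Put it in the
Coulomb gauge as before, translate time by $t_N$, and call the result
$U^{\varepsilon,N}$. It is defined on $[0,T/2]$.

By Theorem \ref{Cone}(b,c), the translates of $(A^N,u^N)$ converge to
$(A,u)$ in $C^l([0,T/2]\times\R^4)$. This gives (a). At $t=t_N$, all
derivatives of $(A^N,u^N)$ of order at most $l$ are $O(e^{-3lN})$. Together
with \eqref{chi} and \eqref{PhiN}, this gives (b) and (c).
\end{proof}

\section{Proof of Theorem \ref{Cone}}
In this section we prove parts (a) and (b). For a real function $R$ on a
Riemannian four-manifold, set
$$
 Q_R(a,w)=\int\abs{da}^2+\abs{\delta a}^2+\abs{dw}^2
 +R^2(\abs a^2+w^2)-4w\,a\cdot\nabla R .
$$

\begin{lemma}\label{Negative}
Let $R=\lambda R_1$, where $R_1$ is smooth, $R_1(p)=0$ and $dR_1(p)\ne0$.
There is $c>0$, independent of $\lambda$, such that for large $\lambda$ some
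nonzero smooth pair $(a,w)$, compactly supported near $p$, satisfies
$$
 Q_R(a,w)\le-c\lambda\int\abs a^2+w^2 .
$$
\end{lemma}

The proof is given in section \ref{Elliptic}. Fix $K=l+7$.

\subsection{The linear equation}
The operator $\LL$ is self-adjoint on $L^2(\Hyp)$. It differs from a
nonnegative operator by a smooth symmetric potential which tends to zero at
infinity. Hence its negative spectrum is discrete. By Lemma
\ref{Negative}, with $p=(1,0)$, its lowest eigenvalue is
$$
 -\mu(\mu+1)\le-c\lambda,\qquad\mu>0 .
$$
Thus $\mu\to\infty$ as $\lambda\to\infty$, and we may assume $\mu\ge2$.

Let $\Pi$ be the projection on the lowest eigenspace. The components
$\alpha$ and $v$ decouple and carry nonnegative operators, so they vanish on
this eigenspace. Choose a smooth $Y_0=(0,a_0,0,w_0)$, supported in some ball
$\rho\le\rho_0$, such that
$$
 Z=(0,a_*,0,w_*):=\frac{\mu+1}{2\mu+1}\,\Pi Y_0\ne0 .
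$$
Then $a_*\ne0$, since otherwise $\langle\LL Z,Z\rangle\ge0$.

The $H^K$ norm is equivalent to $\norm{(\LL+C)^{K/2}\,\cdot\,}_{L^2}$ for
large $C$. By the spectral theorem, solutions of $Y''+Y'+\LL Y=0$ satisfy
\begin{equation}\label{Linear}
 \norm{Y(\sigma)}_K\lesssim e^{\mu\sigma}\norm{Y(0)}_K,\qquad\sigma\ge0 .
\end{equation}
From now on, $Y$ is the solution with $Y(0)=Y_0$ and
$Y'(0)=(\dv a_0+Rw_0,0,0,0)$. On the range of $\Pi$ the characteristic
exponents are $\mu$ and $-\mu-1$, and on its complement the growth rate is
smaller than $\mu$. Since $\Pi Y'(0)=0$, it follows that
\begin{equation}\label{Limit}
 \norm{Y(\sigma)-e^{\mu\sigma}Z}_K=o(e^{\mu\sigma}),
 \qquad\sigma\to+\infty .
\end{equation}

\subsection{The nonlinear equation}
Let $X^N$ solve \eqref{X} with the following data at $\sigma=-N$:
$$
 X=\varepsilon e^{-\mu N}Y_0,\qquad\alpha'=\dv a+Rw,\qquad
 a'=0,\qquad v'=0,\qquad w'=\frac{\gamma'}\gamma\,w .
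$$
Initially $G=0$ and $e=0$. Also $J_\sigma=0$, because $D_\sigma\psi$ is a
real multiple of $\psi$. By Proposition \ref{Gauge}, $X^N$ yields a solution
of \eqref{MKG}, with $u^N=e^{-\sigma}(v+iw)$. By finite speed of
propagation it is supported in $\rho\le\rho_0+\sigma+N$. This is part (a).

Since $H^{K-1}$ is an algebra, for $\sigma\le0$ and
$\norm X_K,\norm{\tilde X}_K\le1$ we have
\begin{equation}\label{Lip}
 \norm{\mathcal N(X)-\mathcal N(\tilde X)}_{H^{K-1}}
 \lesssim\bigl(e^{2\sigma}+\norm X_K+\norm{\tilde X}_K\bigr)
 \norm{X-\tilde X}_K .
\end{equation}
The solution continues, and stays smooth, as long as $\norm{X^N}_K$ is
bounded. Put $Y^N(\sigma)=\varepsilon e^{-\mu N}Y(\sigma+N)$, so that
$\norm{Y^N}_K\le C_0e^{\mu\sigma}$ by \eqref{Linear}. The data of $X^N$ and
$Y^N$ differ by $O(e^{-(\mu+2)N})$. As long as
$\norm{X^N}_K\le2C_0e^{\mu\sigma}\le1$, Duhamel's formula gives
\begin{equation}\label{Boot}
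 \norm{(X^N-Y^N)(\sigma)}_K
 \lesssim e^{\mu\sigma-2N}
 +\int_{-N}^\sigma e^{\mu(\sigma-\nu)}e^{(\mu+2)\nu}\,d\nu
 \lesssim e^{(\mu+2)\sigma}.
\end{equation}
If $T$ is small, independently of $N$ and $\varepsilon$, this improves the
assumed bound. By continuity, \eqref{Boot} and
\begin{equation}\label{Bound}
 \norm{X^N(\sigma)}_K\le2C_0e^{\mu\sigma}
\end{equation}
hold for $-N\le\sigma\le\log T$.

\subsection{Passage to the limit}
By \eqref{Bound}, the equation and the Arzel\`a-Ascoli theorem, every
sequence $N\to\infty$ has a subsequence along which $X^N$ converges in
$C^l_{\rm loc}$ to a solution $X$. By \eqref{Limit} and \eqref{Boot},
\begin{equation}\label{Asymp}
 \norm{X(\sigma)-\varepsilon e^{\mu\sigma}Z}_K\lesssim e^{(\mu+2)\sigma}.
\end{equation}
The difference $W$ of two such limits is $O(e^{(\mu+2)\sigma})$. We may
therefore use Duhamel's formula from $-\infty$, and \eqref{Lip} gives
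$$
 e^{-\mu\sigma}\norm{W(\sigma)}_K\lesssim
 \int_{-\infty}^\sigma e^{2\nu}e^{-\mu\nu}\norm{W(\nu)}_K\,d\nu .
$$
By Gronwall's inequality $W=0$, so the whole family converges.

Finally, \eqref{Asymp} shows that the gauge invariant one-form
$e=a'-d\alpha$, multiplied by $\tau^{-\mu}$, tends to $\varepsilon\mu a_*$
in $L^2(\Hyp)$ as $\tau\to0$. Restricting to a ball on which $a_*\ne0$, we
see that $\varepsilon$ can be recovered from $F$ in any neighborhood of the
origin. This proves (b).

\section{Regularity across the cone}
Here we prove part (c) of Theorem \ref{Cone}. The point is that the fast
growth takes place in a bounded part of $\Hyp$. A signal observed at a
large distance $\rho$ must have left that region near the time
$\sigma-\rho$, when it was still very small.

Choose $\rho_1\ge\rho_0$ with $\lambda e^{-\rho_1}\le1$. By \eqref{Bound} we
may decrease $T$ so that $\abs{\nabla^jX^N}\le1$ for $j\le l+4$. Regard
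\eqref{X} as a linear system,
$$
 X''+X'+\nabla^*\nabla X=B_0X+B_1\cdot\nabla X+B_2X',\qquad X=X^N,
$$
whose coefficients are polynomials in $X,R,dR,\gamma,\gamma'$ and
$m^2e^{2\sigma}$. On $\rho\ge\rho_1$, these coefficients and their spatial
derivatives up to order $l+3$ are bounded \emph{independently of
$\lambda$}.

Fix $\nu\ge-N$. Let $I(\sigma)$ be the $H^{l+3}\times H^{l+2}$ norm of
$(X,X')$ on the set $\rho\ge\rho_1+\sigma-\nu$. The boundary of this region
is null and outgoing, so the energy flux through it has the favorable
sign. Commuting with $\nabla^j$, $j\le l+2$, and using the energy
inequality and \eqref{Bound}, we find
$$
 I(\sigma)\le e^{C_1(\sigma-\nu)}I(\nu)
 \lesssim e^{C_1(\sigma-\nu)+\mu\nu},
$$
where $C_1$ depends only on $l$ and $m$.

Given a point with $\rho\ge\rho_1+1$, take $\nu=\sigma-(\rho-\rho_1-1)$. If
$\nu<-N$, then $X$ vanishes near the point. Otherwise we apply the Sobolev
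inequality on the unit ball about it, and recover the higher
$\sigma$-derivatives from the equation. In both cases,
\begin{equation}\label{Decay}
 \abs{\partial_\sigma^i\nabla^jX^N}\lesssim e^{\mu\sigma-(\mu-C_1)\rho}
 =(t-r)^\mu e^{C_1\rho},\qquad i+j\le l .
\end{equation}
For $\rho\le\rho_1+1$ this follows directly from \eqref{Bound}.

Each Cartesian derivative is $e^{-\sigma}$ times a vector field on
$\R\times\Hyp$ which is $O(e^\rho)$ with all its covariant derivatives. It
therefore costs a factor $e^{\rho-\sigma}=(t-r)^{-1}$, and so does the
passage from $X^N$ to $(A^N_\mu,u^N)$. Also $e^\rho\le(t-r)^{-1}$, since
$\sigma\le0$. Hence \eqref{Decay} implies
$$
 \abs{\partial^\beta(A^N,u^N)}\lesssim(t-r)^{\mu-C_1-l-1},
 \qquad\abs\beta\le l .
$$
It remains to take $\lambda$ so large that $\mu\ge C_1+4l+1$. \qed

\section{Elliptic estimates}\label{Elliptic}
Our remaining task is to prove Lemma \ref{Negative} and Theorem
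\ref{SelfSimilar}.

\subsection{Proof of Lemma \ref{Negative}}
Take normal coordinates $y$ at $p$ with $dR_1(p)=\kappa\,dy^1$, $\kappa>0$.
For a fixed nonzero $h\in C_c^\infty(\R^4)$, put
$$
 z=\sqrt{\lambda\kappa}\,y,\qquad w=h(z),\qquad a=h(z)\,dy^1 .
$$
In the Euclidean metric, $\abs{da}^2+\abs{\delta a}^2=\abs{dw}^2$. On the
support of $h$ we have $R=\sqrt{\lambda\kappa}\,z^1+O(1)$ and
$dR=\lambda\kappa\,dy^1+O(\sqrt\lambda)$, uniformly in $\lambda$.
Consequently, as $\lambda\to\infty$,
$$
 \frac{Q_R(a,w)}{\lambda\kappa\int\abs a^2+w^2}\longrightarrow
 \frac{\int\abs{\nabla h}^2+\bigl((z^1)^2-2\bigr)h^2\,dz}{\int h^2\,dz}.
$$
If $h$ is $e^{-(z^1)^2/2}$ times a cutoff to a large ball, the right side is
as close to $-1$ as we please. \qed

\subsection{The Dirichlet problem in the ball}
Let $B$ be the unit ball of $\R^4$, and $\iota:S^3\to\overline B$ the
inclusion.

\begin{lemma}\label{Dirichlet}
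Let $a_b$ be a smooth real one-form and $f_b$ a smooth complex function on
$S^3$. The functional
$$
 \mathcal E(a,f)=\int_B\abs{da}^2+\abs{df+iaf}^2
$$
has a minimizer among $H^1$ pairs with $\iota^*a=a_b$ and $f|_{S^3}=f_b$. It
can be chosen smooth on $\overline B$, and such that the radial component
of $a$ vanishes near $S^3$.
\end{lemma}

\begin{proof}
We use the standard regularity theorem for the Hodge system on the ball
(see \cite{Sch}). If an $L^2$ form $\beta$ of degree one or two has smooth
tangential boundary values, and $d\beta,\delta\beta\in W^{j,p}$ with
$2\le p<\infty$, then $\beta\in W^{j+1,p}$. Its norm is bounded by the norms
of these three data.

Take a minimizing sequence. Replacing $f$ by its radial projection onto the
disc of radius $\max\abs{f_b}$ does not increase $\abs{df+iaf}$, so we may
assume that $f$ is bounded. A gauge transformation with
$\chi\in H^2\cap H^1_0$ gives $\delta a=0$. Then $a$, and hence $f$, is
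bounded in $H^1$. A weak limit is a minimizer, and it satisfies
$$
 \delta a=0,\qquad\delta da=\Im\bigl(f\,\overline{(d+ia)f}\bigr),\qquad
 \Delta f=-2ia\cdot\nabla f+\abs a^2f .
$$
As $f$ is bounded, $\delta da\in L^2$. Applying the regularity theorem first
to $da$ and then to $a$, we get $a\in H^2$, so $a\in L^q$ for all $q<\infty$.
The last equation gives $f\in W^{2,p}$ for $p<2$, and so $\nabla f\in L^q$ for
$q<4$. Repeating the argument gives $a,f\in W^{2,q}$, first for $q<4$ and
then for all $q<\infty$. Smoothness follows by induction. The radial
component is removed by a gauge function which vanishes on $S^3$, obtained
by integrating along radii and cutting off.
\end{proof}

\subsection{Proof of Theorem \ref{SelfSimilar}}
We look for solutions with $x^\mu A_\mu=0$, and treat the two sides of the
cone separately.

\paragraph{Conformal reduction.}
Inside the cone we have $\alpha=0$, and $a,\psi$ do not depend on $\sigma$.
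Then \eqref{Hyp} reduces to
$$
 \delta da=J,\qquad D^jD_j\psi+2\psi=0 .
$$
Since $\Hyp$ has scalar curvature $-12$, this is the conformally invariant
MKG system in four dimensions. In the ball model, $y=x/(t+\tau)$ and
$(1-\abs y^2)/2=\tau/(t+\tau)$. Thus
\begin{equation}\label{In}
 A=y^*a,\qquad\phi=\frac{f(y)}{t+\tau}
\end{equation}
solves \eqref{MKG} in $r<t$ whenever $(a,f)$ is a critical point of
$\mathcal E$.

Outside the cone, the same computation holds with de Sitter space, of
scalar curvature $12$, in place of $\Hyp$. Its metric is
$(-d\theta^2+g_{S^3})/\cos^2\theta$, where $\sin\theta=t/r$. Thus
\begin{equation}\label{Out}
 A=(\theta,x/r)^*\tilde a,\qquad\phi=\frac{\tilde f(\theta,x/r)}r
\end{equation}
solves \eqref{MKG} in $r>t$ whenever $(\tilde a,\tilde f)$ solves MKG with
mass $1$, the conformal value, on the cylinder $[0,\pi/2)\times S^3$. Our
hypotheses say precisely that the data come from smooth data on $S^3$
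which obey the Gauss law.

\paragraph{The exterior solution.}
We use the following result of Eardley-Moncrief \cite{EM}; see also
Klainerman-Machedon \cite{KM}.

\begin{plaintheorem}
On $\R^{1+3}$, massless MKG has a global smooth solution for all data
$A_j,F_{0j},\phi,D_0\phi$ which lie in every $H^k(\R^3)$ and satisfy the Gauss
law.
\end{plaintheorem}

It transfers to the cylinder by a familiar patching argument (compare
\cite{Ta}). The domain of dependence of a ball of radius $3\pi/4$ in $S^3$
is conformal to that of a bounded ball in $\R^3$. Cut off the transferred
data outside the latter ball. If $h$ is the resulting defect in the Gauss
law, it is removed by adding the radial electric field
$r^{-2}\int_0^rh\,r^2dr$. This field vanishes on the ball and lies in every
$H^k$. The theorem now gives a smooth solution in the domain of dependence,
which we put in the gauge $\tilde a_\theta=0$. These domains cover
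$[0,\pi/2]\times S^3$, and the solutions agree on overlaps by local
uniqueness of smooth solutions. So $(\tilde a,\tilde f)$ exists and is smooth
up to and including $\theta=\pi/2$.

\paragraph{Matching.}
Let $(a_b,f_b)$ be the value of $(\tilde a,\tilde f)$ at $\theta=\pi/2$, and
take $(a,f)$ from Lemma \ref{Dirichlet}. Define $(A,\phi)$ by \eqref{In} and
\eqref{Out}. Near the cone, $A$ has only angular components. On each side,
$A$ and $\phi$ are smooth functions of $\abs{t-r}^{1/2}$, $t+r$ and $x/r$.
Their traces agree, because $t+\tau=r$ on the cone.

Hence the fields and all their tangential derivatives are continuous across
the cone, and one transversal derivative of any of them is a locally
integrable function. In the coordinates $t-r$, $t+r$, $x/r$, no term of
\eqref{MKG} contains more than one transversal derivative when $A$ is
angular. So the equations hold as distributions for $t>0$. By homogeneity,
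\begin{equation}\label{Wbound}
 \abs{(A,\phi)}\lesssim(t+r)^{-1},\qquad
 \abs{\partial(A,\phi)}\lesssim(t+r)^{-3/2}\abs{t-r}^{-1/2}.
\end{equation}
These majorants are bounded in $L^p_{\rm loc}$ for every $p<2$, uniformly in
$t\ge0$. Together with continuity off the cone, this shows that
$(A,\phi)\in\W$ and that the data are attained. Part (a) is proved.

\paragraph{Non-uniqueness.}
For the data in (b), $\tilde a=0$ and
$\tilde f=\lambda(x^1/r)\cos2\theta$. Thus $a_b=0$ and $f_b=-\lambda y^1$. One
critical point of $\mathcal E$ is $(0,R)$, where now $R=-\lambda y^1$. It
gives a solution with $F=0$. For compactly supported $(a,w)$, an integration
by parts shows that the quadratic part of $\mathcal E(a,R+iw)$ is
$$
 \int_B\abs{da}^2+\abs{dw+Ra}^2-2w\,a\cdot\nabla R
 =Q_R(a,w)-\int_B(\dv a+Rw)^2 .
$$
By Lemma \ref{Negative}, $(0,R)$ is not a minimizer when $\lambda$ is large.

Let $(a,f)$ be a minimizer. If $da=0$, then $a=d\chi$ with $\chi=0$ on $S^3$.
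In that case $e^{i\chi}f$ is harmonic and so equals $R$, a contradiction.
Therefore $da\ne0$. Since the boundary values are real, $(-a,\overline f)$ is
also a minimizer. We have found three self-similar solutions, with fields
$0$, $F$ and $-F$, where $F\ne0$. \qed

\section*{Appendix}
We prove Lemma \ref{Free}. The self-similar solution with $F=0$ just
obtained is, for any $\lambda$,
$$
 \Psi=\lambda\Bigl(\frac{x^1}{r^2}-\frac{2tx^1(t-\tau)}{r^4}\Bigr).
$$
It equals $-\lambda x^1/(t+\tau)^2$ in $r<t$. By the matching argument,
$\square\Psi=0$ as a distribution for $t>0$, the bounds \eqref{Wbound} hold,
and the data of $\Psi$ are $(\lambda x^1/r^2,0)$.

Put $q=t^2-r^2$ and $g(q)=\sum_{j\ge0}(-m^2q)^j/(2j+1)!$. This entire
function satisfies $4qg''+6g'+m^2g=0$. Since
$x^\mu\partial_\mu\Psi=-\Psi$,
$$
 \square(g\Psi)=(-4qg''-10g')\Psi-4g'x^\mu\partial_\mu\Psi=m^2g\Psi .
$$
Inside the cone, $g=\gamma$ and $g\Psi=e^{-\sigma}\gamma R$. At $t=0$ we have
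$g=\sinh(mr)/mr$ and $\partial_tg=0$. Thus $\Phi-g\Psi$ is a free
Klein-Gordon wave whose data are smooth and vanish near the origin. It is
smooth, and by finite speed of propagation it vanishes on $r\le t\le T$ if
$T$ is small. All the assertions of the lemma follow. \qed

\end{document}
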